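\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\oW}{\overline{W}}

\begin{document}

\title[Bounding the number of classes of maximal subgroups]{Bounding the number of classes of maximal subgroups in terms of the class number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Aschbacher and Guralnick proved that a finite solvable group has fewer conjugacy classes of maximal subgroups than conjugacy classes of elements, and conjectured the same for every finite group. We confirm this for all but finitely many finite groups. More precisely, a non-solvable group with $k$ conjugacy classes has at most $k-(2-o(1))\sqrt{k}$ classes of maximal subgroups, and the coefficient $2$ is best possible.
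\end{abstract}
\maketitle

\section{Introduction}

For a finite group $G$, write $k(G)$ for the number of conjugacy classes of elements and $m(G)$ for the number of conjugacy classes of maximal subgroups. Thus $k(G)$ counts the irreducible complex representations of $G$, while $m(G)$ counts its primitive permutation representations.

In the early 1980s Aschbacher and Guralnick (see \cite{AG1,AG2}) conjectured that $m(G)<k(G)$ for every finite group $G$, and proved this for solvable groups. Later work concentrated on almost simple groups. Liebeck and Shalev \cite{LSh} treated symmetric groups of large degree, and Liebeck, Martin and Shalev \cite{LMS} treated groups of Lie type of bounded rank over large fields. Guralnick, Larsen and Tiep \cite{GLT} removed the restriction on the rank (see also H\"as\"a \cite{Hasa}), so the conjecture is known for all sufficiently large almost simple groups.

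We remove all assumptions on the structure of the group.

\begin{theorem}
\label{main}
Every finite group $G$ of sufficiently large order satisfies $m(G)<k(G)$.
\end{theorem}

The threshold is not explicit, and we do not decide the conjecture for the finitely many groups below it.

Elementary abelian $2$-groups have $m(G)=k(G)-1$. For non-solvable groups we prove a stronger inequality.

\begin{theorem}
\label{sharp}
There is a constant $c$ such that every non-solvable finite group $G$ satisfies
$$m(G)\leq k(G)-2\sqrt{k(G)}+c\,(\log k(G))^{63}.$$
On the other hand, $m(G)>k(G)-2\sqrt{k(G)}$ for infinitely many perfect groups $G$.
\end{theorem}

The approach comes from the treatment of affine groups by Mar\'oti and Simion \cite{MS}. They show that an irreducible group $H\leq \mathrm{GL}(V)$ is, up to an abelian subgroup, very small compared with $V$, unless it has a large alternating composition factor or one of Lie type in the characteristic of $V$. A small group has many orbits on $V$, and the two exceptional families supply many classes of their own. We use this alternative to compare the class number of $V\rtimes H$ with $|H^1(H,V)|$, the number of classes of complements to $V$. Most of the work is in defining characteristic, where the extremal examples for Theorem \ref{sharp} occur. The proofs depend on the classification of finite simple groups.

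Logarithms are to base $2$. The constants implied by $O$ and $\gg$ are absolute.

\section{Affine groups}
\label{affine}

This section leads up to Proposition \ref{affineprop}. For a finite group $H$ and a finite $\F_pH$-module $V$ with dual $V^*$, put $k_0(H,V)=k(V\rtimes H)-k(H)$. Clifford theory gives
\begin{equation}
\label{clifford}
k_0(H,V)=\sum_{\lambda}k(H_\lambda),
\end{equation}
where $\lambda$ runs over representatives of the $H$-orbits on $V^*\setminus\{0\}$ and $H_\lambda$ is the stabilizer of $\lambda$.

\begin{lemma}
\label{count}
The following hold.
\begin{enumerate}
\item[(i)] With $x$ running over representatives of the non-trivial classes of $H$,
$$k_0(H,V)\geq \frac{|V|-1}{|H|}+\sum_x\big(|C_{V^*}(C_H(x))|-1\big).$$
\item[(ii)] If $K\leq H$ and $W$ is a direct summand of the $K$-module $V$, then $k_0(H,V)\geq k_0(K,W)/|H:K|$.
\item[(iii)] If $Z\leq Z(H)$ acts trivially on $V$, then $k_0(H/Z,V)\geq k_0(H,V)/|Z|$.
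\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{clifford}, $k_0(H,V)$ is the number of $H$-orbits on pairs $(x,\lambda)$ with $\lambda\neq0$ and $x\in H_\lambda$. Sorting these by the class of $x$ gives (i). By the orbit counting lemma, $|H|\,k_0(H,V)$ is the number of triples $(x,y,\lambda)$ with $\lambda\ne0$ and with $x$, $y$ commuting elements of $H_\lambda$. This gives (ii) and (iii).
\end{proof}

\begin{lemma}
\label{extend}
Let $N$ be a non-solvable normal subgroup of a finite group $G$. Then there are at least $k(G/N)$ irreducible characters $\chi$ of $G$ such that $N\not\leq\ker\chi$ and $G/\ker\chi$ has a non-abelian minimal normal subgroup. In particular, $k(G)\geq 2k(G/N)$.
\end{lemma}

\begin{proof}
Let $A/B$ be a non-abelian chief factor of $G$ with $A\leq N$. By \cite[Theorems 2--4 and Lemma 5]{BCLP}, some non-trivial irreducible character of $A/B$ extends to $G/B$. By Gallagher's theorem, $k(G/A)\geq k(G/N)$ irreducible characters of $G$ lie over it. The kernel of each of them meets $A$ in $B$.
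\end{proof}

Let $X$ be an almost simple group with socle $S$, and let $U$ be a faithful irreducible $\F_pX$-module. Call $(X,U)$ \emph{bad} if
$$H^1(X,U)\neq0\quad\text{and}\quad |H^1(X,U)|>\tfrac23\,k_0(X,U).$$
Until Proposition \ref{affineprop} we fix a bad pair and an irreducible $S$-submodule $W$ of $U$. Put $F=\mathrm{End}_S(W)$, $n=\dim_FW$ and $\eta=\dim_FH^1(S,W)$.

\begin{lemma}
\label{small}
We have $|H^1(X,U)|\leq |F|^\eta\leq|W|^{1/2}$ and
\begin{equation}
\label{bad}
|F|^\eta>\frac{2\,k_0(S,W)}{3\,|\Out(S)|}.
\end{equation}
If $|W|$ is sufficiently large, then $|W|\leq|S|^3$, and either $|F|^\eta\leq(\log|S|)^2$ or $S$ is of Lie type in characteristic $p$.
\end{lemma}

\begin{proof}
The module $U$ embeds in the module induced from $W$, and the quotient has no trivial $S$-composition factor. The long exact sequence and Shapiro's lemma show that $H^1(X,U)$ embeds in $H^1(S,W)$. Together with Lemma \ref{count}(ii) this gives \eqref{bad}. The inequality $\eta\leq n/2$ is the theorem of Guralnick and Hoffman \cite{GH}.

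Recall that $|\Out(S)|=O(\log|S|)$. If $|W|>|S|^3$, then \eqref{bad} and Lemma \ref{count}(i) give $|W|^{1/2}\gg|W|^{2/3}/\log|W|$, so $|W|$ is bounded. Hence we may assume that $|W|\leq|S|^3$ and that $S$ is large. As $n\leq3\log|S|$, the bounds of Landazuri and Seitz \cite{LS} show that $S$ is not of Lie type in characteristic different from $p$.

Let $S=\mathrm{Alt}(d)$. Then $n\leq 3d\log d$, so $W$ is the fully deleted permutation module by \cite[Theorem 7]{James}, and $F=\F_p$. Also $p\leq d$, since $\eta>0$. Let $x$ be a $3$-cycle if $p\neq3$ and a double transposition if $p=3$. Choose $y$ with $S=\langle x,y\rangle$ (see \cite{GK}). A cocycle is determined by its values at $x$ and $y$, and the first of these lies in $[W,x]$. Thus $\eta\leq\dim[W,x]\leq2$ and $|F|^\eta\leq d^2\leq(\log|S|)^2$.
\end{proof}

In the next four lemmas we assume that $|W|\leq|S|^3$ and that $S$ is of Lie type over the field of size $q=p^f$. Let $\mathbf G$ be the corresponding simply connected algebraic group, of rank $r$ and dimension $D$. Then $|S|\leq q^D$, and $|S|\leq q^{D/2}$ for Suzuki and Ree groups. By Steinberg's theorems (see \cite[Section 5.4]{KL}),
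$$\oW:=W\otimes_F\overline{\F}_p\cong\bigotimes_{i\in I}W_i^{(p^i)},$$
where $I\subseteq\{0,\dots,f-1\}$ and the $W_i$ are non-trivial restricted irreducible $\mathbf G$-modules. Each $W_i$ has at least $r+1$ non-zero weights, and $(\dim W_i)^2>D$.

Put $j=|I|$, $|F|=p^g=q^\gamma$ and $e=f/\gcd(f,g)$. The $S$-module $\oW$ is isomorphic to its twist by $p^g$. Hence $I$ is a union of cosets of the subgroup of order $e$ in $\mathbb Z/f\mathbb Z$, and the $W_i$ belonging to one coset agree up to graph automorphisms. We record that
\begin{equation}
\label{gamma}
e\mid j,\qquad \gamma\geq 1/e,\qquad \gamma n\leq3D.
\end{equation}

The next proof uses commuting subgroups in the manner of Alperin and Gorenstein \cite{AlG}.

\begin{lemma}
\label{largerank}
The rank $r$ is bounded by an absolute constant.
\end{lemma}

\begin{proof}
Suppose that $r$ is large. Then $S=L/Z(L)$, where $L$ is $\SL(E)$, $\mathrm{SU}(E)$, $\mathrm{Sp}(E)$ or $\Omega(E)$, and in the last three cases the form on $E$ is non-degenerate. By \eqref{gamma}, $(r+1)^j/j\leq \gamma n\leq9r^2$, so $j\leq2$ and $n\leq18r^2$. By \cite[Theorem 5.1]{Lubeck}, up to duality each $W_i$ has highest weight $\omega_1$, $\omega_2$, $2\omega_1$ or, in type $A$, $\omega_1+\omega_r$. Here $\omega_1$ affords the natural module, and it is the only possibility when $j=2$. Thus $\oW$ is a composition factor of $E_1\otimes E_2$, where each $E_i$ is either the trivial module or a Frobenius twist of the natural module or of its dual.

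We first bound $\eta$. Write $E=Y_0\oplus Y_1\oplus\dots\oplus Y_l$ with $5\leq\dim Y_0\leq12$ and $p\nmid l$. In the linear case $Y_1,\dots,Y_l$ have dimension $2$. Otherwise the sum is orthogonal and each of $Y_1,\dots,Y_l$ is a sum of two totally singular $2$-spaces in duality. For $i\ge1$, a cyclic subgroup of order $q+1$ of $\SL_2(q)$ acts on $Y_i$ without non-zero fixed vectors. This gives a $p'$-subgroup $A=C_{q+1}\wr C_l$ of $L$. Let $A_0$ be the product of the factors $C_{q+1}$ acting on $Y_2,\dots,Y_l$, and let $B\leq L$ be the quasisimple classical group on $Y_0\oplus Y_1$. Then $B$ centralizes $A_0$. By the commutator relations, the $A$-conjugates of $B$ generate a subgroup containing all root subgroups with respect to a standard basis, so $L=\langle A,B\rangle$.

Every class in $H^1(L,\oW)\cong H^1(S,\oW)$ contains a cocycle vanishing on $A$. Such a cocycle is determined by its restriction to $B$, which takes values in $C_{\oW}(A_0)$. Since $A_0$ is a $p'$-group, this $B$-module is a section of $C_{E_1\otimes E_2}(A_0)$. The latter is the direct sum of $C_{E_1}(A_0)\otimes C_{E_2}(A_0)$, of dimension at most $16^2$, and a trivial $B$-module. The group $B$ is perfect and $2$-generated, so a composition factor $M$ has $Z^1(B,M)=0$ if it is trivial and $\dim Z^1(B,M)\leq2\dim M$ in general. It follows that $\eta\leq512$. Since $|F|\leq q^2$, we get $|F|^\eta\leq q^{1024}$.

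By the list of highest weights, the stabilizer of a highest weight vector of $W^*$ has a classical composition factor $S_0$ of rank at least $r-4$ over $\F_q$. Its class number is at least the number of $\mathrm{Aut}(S_0)$-orbits on $S_0$, by \cite[Lemma 2.5]{Pyber}. The simply connected version of $S_0$ has at least $q^{r-4}$ semisimple classes and a center of order $O(q)$. Both $|\Out(S_0)|$ and $|\Out(S)|$ are $O(q^2)$. Now \eqref{clifford} and \eqref{bad} give $q^{1024}\gg q^{r-9}$, which bounds $r$.
\end{proof}

We now assume that $q$ is sufficiently large. By \eqref{gamma} and Lemma \ref{largerank}, $2^j/j\leq\gamma n=O(1)$. Thus $j$ and $n$ are bounded, and $\gamma$, whose denominator is $e$, takes finitely many values. The restricted modules $W_i$ have bounded dimension, so their weights lie in a fixed finite set. Since $\eta>0$, the group $S$ has a faithful module of dimension $n+1$ which is not completely reducible. This forces $p\leq n+2$, by \cite[Theorem A]{Guralnick}. Hence $f$ is large. Replacing $\oW$ by a Frobenius twist, we arrange that
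\begin{equation}
\label{gap}
0\in I\subseteq[0,(1-1/j)f].
\end{equation}

Let $\Phi$ be the root system of $\mathbf G$, $\Lambda$ its weight lattice and $h$ its Coxeter number. Then $|\Phi|=rh$, $D=r(h+1)$ and $h>r$. Let $z$ be the multiplicity of the weight $0$ in the $\mathbf G$-module $\oW$. For $\alpha\in\Phi$ let $a_\alpha$ be the total multiplicity of the weights $p^i\alpha$ with $i\in\mathbb Z$, and let $a$ be the sum of the $a_\alpha$ over the simple roots. Let $u$ be the total multiplicity of all remaining weights. The number $a_\alpha$ depends only on the length of $\alpha$, and among the roots of a given length the proportion of simple roots is $1/h$. Therefore
\begin{equation}
\label{weights}
n=ha+z+u.
\end{equation}
Part (i) of the next lemma is a form of the bound of Cline, Parshall and Scott \cite{CPS}.

\begin{lemma}
\label{ineq}
Suppose that $S$ is not a Suzuki or Ree group. Then
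\begin{enumerate}
\item[(i)] $\eta\leq a-z$, and $\eta\leq a_\alpha$ if $S=\mathrm{PSL}_{r+1}(q)$ and $z=0$;
\item[(ii)] $\gamma\eta\geq\gamma n-D$;
\item[(iii)] $\gamma\eta\geq r+\gamma z$ if $z>0$;
\item[(iv)] $\gamma\eta\geq r-1+\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $S=L/Z(L)$, where $L$ is the group of fixed points of a Frobenius map of $\mathbf G$. This map acts on $\Lambda$ as $q\tau$ with $\tau$ an isometry. Let $PT$ be the standard Borel subgroup of $L$, with $P$ a Sylow $p$-subgroup and $T$ a maximal torus.

A weight is trivial on $T$ exactly when it lies in $(q\tau-1)\Lambda$, and the non-zero elements of this lattice have length $\gg q$. By \eqref{gap}, the weights of $\oW$ have length $O(q^{1-1/j})$. Hence $\dim C_{\oW}(T)=z$. Also $C_{\oW}(PT)=0$, since $C_{\oW}(P)$ is the highest weight line.

Let $\mathcal Z$ be the space of cocycles $PT\to\oW$ vanishing on $T$. It maps onto $H^1(PT,\oW)$ with kernel of dimension $z$, and $H^1(L,\oW)$ embeds in $H^1(PT,\oW)$. So $\eta\leq\dim\mathcal Z-z$. The members of $\mathcal Z$ are the $T$-equivariant cocycles on $P$. Filtering $\oW$ by $PT$-submodules, we obtain
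$$\dim\mathcal Z\leq\sum_\mu\dim\mathrm{Hom}_T(P,\mu),$$
where $\mu$ runs over the weights of $\oW$ with multiplicity, viewed as $1$-dimensional $T$-modules. As $q$ is large, $[P,P]$ consists of the elements of $P$ whose simple root coordinates vanish \cite[Lemma 7]{Howlett}. Thus $\mathrm{Hom}(P,\overline{\F}_p)$ has a basis consisting of the $p^i$-th powers of these coordinates, where $i$ runs over any $f$ consecutive integers. We take $-f/(2j)<i\leq f-f/(2j)$. Suppose that $\mu$ agrees on $T$ with $p^i\alpha$, where $\alpha$ is simple, and put $s=\max\{0,-i\}$. Then $p^s\mu-p^{s+i}\alpha$ lies in $(q\tau-1)\Lambda$ and has length $O(q^{1-1/(2j)})$. Hence $\mu=p^i\alpha$. This proves that $\dim\mathcal Z\leq a$.

If $z=0$, then a cocycle on $L$ which vanishes on $T$ also vanishes on $N_L(T)$. The group $\SL_{r+1}(q)$ is generated by $N_L(T)$ and one root subgroup $P_\alpha$. The same count with $P_\alpha$ in place of $P$ completes the proof of (i).

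By \eqref{bad} and Lemma \ref{count}(iii), $q^{\gamma\eta}\gg k_0(L,W)/\log q$. All exponents in (ii)--(iv) belong to a fixed finite set. So it suffices to show, in each case, that $k_0(L,W)\gg q^\kappa$ where $\kappa$ is the right-hand side. We use Lemma \ref{count}(i), whose first term gives (ii).

The torus $T$ contains $\gg q^r$ pairwise non-conjugate regular elements. Each has centralizer $T$, which fixes $q^{\gamma z}$ vectors of $W^*$. This gives (iii).

By (i) we have $a>0$. Choose a $\tau$-fixed root $\alpha$ with $a_\alpha>0$. (If $\tau\neq1$, all roots have the same length and we take the highest root.) Let $T_\alpha$ be the kernel of $\alpha$ on $T$. It contains $\gg q^{r-1}$ pairwise non-conjugate elements $t$ on which no root other than $\pm\alpha$ is trivial. For such $t$ and for $1\neq x\in P_\alpha$ we have $C_L(tx)=T_\alpha P_\alpha$. The $F$-space $C_{W^*}(T_\alpha)$ is non-zero because $a_\alpha>0$, so the $p$-group $P_\alpha$ fixes at least $q^\gamma$ of its vectors. This gives (iv).
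\end{proof}

\begin{lemma}
\label{rankone}
We have $F=\F_q$ and $\eta=1$. Moreover, either $S=\SL_2(q)$ with $q$ even and $n=2$, or $S$ is $\mathrm{PSL}_2(q)$ or ${}^2B_2(q)$ and $n=4$.
\end{lemma}

\begin{proof}
First let $S$ be ${}^2B_2(q)$, ${}^2G_2(q)$ or ${}^2F_4(q)$. Then $\gamma n$ is at most $15$, $21$ or $78$, and $\dim W_i$ lies in $\{4\}$, $\{7,27\}$ or $\{26,246,4096\}$, respectively. Since $f$ is odd, so is $e$. By \eqref{gamma} it follows that $j=1$, $F=\F_q$ and $n=4$, $7$ or $26$. For these minimal modules $\eta\leq1$, by \cite{JP} (see also \cite{Sin1,Sin2}). In the two Ree cases $0$ is a weight, and the argument for Lemma \ref{ineq}(iii) gives $k_0(S,W)\gg q^2$, contrary to \eqref{bad}.

In all other cases Lemma \ref{ineq} applies. By part (i) and \eqref{weights}, $n\geq h\eta+(h+1)z+u$. Hence part (ii) gives
\begin{equation}
\label{upper}
\gamma n\leq \frac{hD}{h-1}\leq D+r+2.
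\end{equation}
If $z>0$, then parts (ii) and (iii) give $r(h+1)\geq\gamma(n-\eta)\geq r(h-1)+\gamma(2hz+u)$, that is,
\begin{equation}
\label{zero}
\gamma(2hz+u)\leq2r.
\end{equation}

Suppose that $e\geq2$. If $j\geq2e$, then $\gamma n\geq(D+1)^e/e>2D$, contrary to \eqref{upper}. So $I=\{0,f/e,\dots,(e-1)f/e\}$. Consider a weight $\sum_{i\in I}p^i\mu_i$, where each $\mu_i$ is a non-zero weight of $W_i$. Its length tends to infinity with $f$. It is congruent to $\mu_0$ modulo $p^{f/e}\Lambda$, so it is divisible only by a bounded power of $p$. Hence it is counted by $u$, and $u\geq(r+1)^e\geq2re$. Thus $\gamma u\geq 2r$, and \eqref{zero} forces $z=0$. The $W_i$ agree up to graph automorphisms, so none of them has the weight $0$. But then $u=n$ and $\eta\leq a=0$, a contradiction.

Therefore $e=1$ and $\gamma$ is a positive integer. Since $h>r$, \eqref{zero} again forces $z=0$. By Lemma \ref{ineq}(iv), $\gamma\eta\geq r$.

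Suppose that $r\geq2$ and $j\geq2$. Compare \eqref{upper} with the least dimensions of non-trivial modules \cite[Table 5.4.C]{KL}. We find that $\Phi$ has type $A_r$, that $\gamma=1$ and $j=2$, and that each $W_i$ is the natural module or its dual. For a unitary group such a module has $\gamma=2$, so $S=\mathrm{PSL}_{r+1}(q)$. Now $r(r+1)a_\alpha\leq n=(r+1)^2$, and Lemma \ref{ineq}(i) gives $\eta\leq a_\alpha\leq1<r$, a contradiction.

Suppose that $r\geq2$ and $j=1$, so that $\oW$ is restricted. Assume first that $\Phi$ has two root lengths and $p=2$, or that $\Phi$ has type $G_2$ and $p=3$. Then $\gamma=1$, and so $|\Phi|\leq h\eta\leq n\leq|\Phi|+2r+2$. By the tables in \cite{Lubeck}, the only such module is the $14$-dimensional module for $G_2$ with $p=2$, which has $z=2$. In the remaining cases, Premet's theorem \cite{Premet} says that $\oW$ has the same set of weights as the corresponding module in characteristic $0$. Since $a>0$, some $p^i\alpha$ is a weight. Here $i\geq0$, as a root lies in $p\Lambda$ only in type $C$ with $p=2$. Thus the weights lie in the root lattice, and $z>0$. Both cases contradict $z=0$.

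We are left with $r=1$, $\gamma=1$ and $n\leq6$. Identify $\Lambda$ with $\mathbb Z$, so that the roots are $\pm2$. If $j=1$, then all weights are odd since $z=0$. So $a>0$ forces $p=2$, whence $n=2$. If $j=2$ and $n=6$, then $p$ and all weights are odd, so $a=0$, which is impossible. If $j=2$ and $n=4$, then the positive weights are $p^i\pm1$ for some $i\geq1$. Their ratio is not a power of $p$, so $\eta\leq a\leq1$. In the case $n=2$ we also have $\eta\leq a=1$.
\end{proof}

\begin{lemma}
\label{natural}
The group $X$ is $\SL_2(q)$ with $q$ even, and $U$ is its natural module.
\end{lemma}

\begin{proof}
By Lemmas \ref{small} and \ref{rankone}, $|H^1(X,U)|\leq q$ and $|X:S|\leq2f$. In each of the groups $\mathrm{PSL}_2(q)$, $\mathrm{PGL}_2(q)$ and ${}^2B_2(q)$, the centralizer of a non-trivial $p$-element is a $p$-group. Such a centralizer fixes at least $q$ vectors in every non-zero module over $\F_q$.

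If $U\neq W$, then Lemma \ref{count} gives $k_0(X,U)\geq(q^2-1)/(2f)$, and the pair is not bad. So $U=W$, and likewise $k_0(X,U)\geq(q-1)/(2f)$. The group $X$ acts semilinearly on the $1$-dimensional $F$-space $H^1(S,W)$, and $H^1(X,U)$ is the set of fixed points. If $X$ acts non-trivially on $F$, then $|H^1(X,U)|\leq\sqrt q$, and again the pair is not bad.

Thus $X$ acts $F$-linearly on $W$. Since $F=\F_q$, no non-trivial field automorphism fixes the isomorphism type of $\oW$. Hence $X\leq\mathrm{PGL}_2(q)$ or $X={}^2B_2(q)$. Suppose that $n=4$. In the first case Lemma \ref{count}(i) gives $k_0(X,U)\geq q+(q-1)$. In the second case there are three classes of non-trivial $2$-elements, so $k_0(X,U)\geq3(q-1)$. Neither pair is bad. Therefore $n=2$, and the lemma follows.
\end{proof}

If $q\geq4$ is even and $V$ is the natural module for $H=\SL_2(q)$, then
\begin{equation}
\label{sl2}
|H^1(H,V)|=q=k_0(H,V).
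\end{equation}
For the first equality see \cite{CPS}. The second holds because $H$ is transitive on $V^*\setminus\{0\}$ with abelian stabilizers of order $q$.

\begin{proposition}
\label{affineprop}
There is a constant $c_1\geq1$ with the following property. If $H$ is a non-solvable finite group and $V$ is a faithful irreducible $\F_pH$-module, then one of the following holds.
\begin{enumerate}
\item[(i)] $|H^1(H,V)|\leq\frac23k_0(H,V)$.
\item[(ii)] Both $|H^1(H,V)|$ and $|\mathrm{End}_H(V)|$ are at most $c_1(\log|H|)^2$.
\item[(iii)] $H=\SL_2(q)$ with $q\geq4$ even, and $V$ is its natural module.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume that (i) fails. If $H^1(H,V)=0$, then $k_0(H,V)=1$, so $H$ acts regularly on $V^*\setminus\{0\}$. As $H$ is non-solvable, Zassenhaus's classification of near-fields \cite{Zassenhaus} gives $|V|\leq59^2$, and (ii) holds. So let $H^1(H,V)\neq0$. Then $|\mathrm{End}_H(V)|\leq|H^1(H,V)|$.

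We reduce to an almost simple group in the standard way (compare \cite{AG2}). Let $N$ be a minimal normal subgroup of $H$. Since $C_V(N)=0$, we have $H^1(H,V)\cong H^1(N,V)^H$. So $N$ is not a $p'$-group, and $N=S_1\times\dots\times S_t$ with the $S_i$ non-abelian simple.

If $M$ is a module for a group $S\times C$ and is completely reducible for $S$, then
\begin{equation}
\label{kunneth}
H^1(S,M)^C\cong H^1(S,C_M(C)),
\end{equation}
as one sees by writing each $S$-homogeneous component as a tensor product. It follows that an irreducible $N$-submodule of $V$ with non-zero first cohomology is centralized by all but one of the $S_i$. By Clifford's theorem, $V$ is the direct sum of the $[V,S_i]$. Hence $V$ is induced from the irreducible module $U=[V,S_1]$ of $K=N_H(S_1)$, and
$$H^1(H,V)\cong H^1(K,U)\cong H^1(S_1,U)^K.$$
By \eqref{kunneth}, the normal subgroup $C=C_K(S_1)$ of $K$ has non-zero fixed points on $U$, so it acts trivially. Thus $U$ is a faithful irreducible module for the almost simple group $X=K/C$, and $H^1(H,V)\cong H^1(X,U)$.

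View $U^*$ as a summand of $V^*$. For $0\neq\lambda\in U^*$ we have $H_\lambda=K_\lambda$ and $K_\lambda/C=X_\lambda$, and distinct $K$-orbits of such $\lambda$ lie in distinct $H$-orbits. So $k_0(H,V)\geq k_0(X,U)$ by \eqref{clifford}, and the pair $(X,U)$ is bad. If $t>1$, then $C$ is non-solvable, and Lemma \ref{extend} even gives $k_0(H,V)\geq2k_0(X,U)$.

By Lemmas \ref{small}, \ref{largerank} and \ref{natural}, either (ii) holds with a suitable $c_1$, or $U$ is the natural module for $X=\SL_2(q)$ with $q$ even. In the latter case \eqref{sl2} and the failure of (i) force $t=1$. Then $V=U$ and $C=1$, so (iii) holds.
\end{proof}

\section{Non-abelian chief factors}
\label{nonabelian}

Here we show, in Proposition \ref{nonabprop}, that maximal subgroups which are not of affine type are few. We begin with the known results on almost simple groups.

\begin{lemma}
\label{almostsimple}
An almost simple group $X$ has $O((\log|X|)^6)$ classes of maximal subgroups not containing its socle.
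\end{lemma}

\begin{proof}
The number of classes is $O(d)$ if the socle is $\mathrm{Alt}(d)$, by \cite{LSh,LMS}. It is $O(r^6+r\log\log q)$ if the socle is of Lie type of rank $r$ over $\F_q$, by \cite[Theorem 1.2]{GLT}. The sporadic groups affect only the constant.
\end{proof}

The case division in the next proof is that of Aschbacher and Scott \cite{AS} and Kov\'acs \cite{Kovacs}. A related count appears in \cite{LPS}.

\begin{lemma}
\label{supplements}
Let $N$ be a non-abelian minimal normal subgroup of a finite group $G$. Then $G$ has $O((\log|G|)^6)$ classes of maximal subgroups not containing $N$.
\end{lemma}

\begin{proof}
Write $N=S_1\times\dots\times S_t$ with simple factors, and put $S=S_1$ and $K=N_G(S)$. Let $\phi\colon K\to\mathrm{Aut}(S)$ be the conjugation map, and put $X=\phi(K)$. Let $M$ be a maximal subgroup with $G=MN$, and put $M_1=M\cap K$. Then $M$ is transitive on the $S_i$, and $X=\phi(M_1)S$. Note that if $M$ normalizes a subgroup $R$ with $1<R<N$, then $M=N_G(R)$.

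Suppose that $\phi(M_1)$ lies in a maximal subgroup $Y$ of $X$. Then $R_1=Y\cap S$ is a proper subgroup of $S$. It is non-trivial, by a well-known consequence of the solvability of $\Out(S)$ (see \cite{AS}). The product $R$ of the $t$ conjugates of $R_1$ under $M$ satisfies $M=N_G(R)$. Since $X=YS$, all $K$-conjugates of $R_1$ are $S$-conjugate, so the $N$-class of $R$ depends only on the $X$-class of $Y$. Lemma \ref{almostsimple} therefore deals with these $M$.

Now let $\phi(M_1)=X$. The projection of $M\cap N$ to $S$ is normal in $X$, so it is $S$ or $1$.

In the first case $M\cap N$ is a product of full diagonal subgroups. Whenever $S_i$ and $S_{i'}$ are involved in the same diagonal, we obtain an isomorphism $\theta_{ii'}\colon S_i\to S_{i'}$. Choose $b\neq1$ for which $\theta_{1b}$ is defined. Let $R$ consist of those $(x_1,\dots,x_t)\in N$ with $x_{i'}=\theta_{ii'}(x_i)$ for all $(i,i')$ in the $G$-orbit of $(1,b)$. Then $M=N_G(R)$. The $N$-class of $R$ is determined by these $\theta_{ii'}$ modulo inner automorphisms. Since $G=MN$, they are in turn determined by $\theta_{1b}$ modulo inner automorphisms. So this case gives at most $t\,|\Out(S)|$ classes.

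In the second case $M$ is a complement to $N$. Define an epimorphism $\psi\colon K\to X$ by $\psi(xy)=\phi(x)$ for $x\in M_1$ and $y\in N$. It determines the subgroup
$$M_1S_2\cdots S_t=\{g\in K:\phi(g)=\psi(g)\},$$
and this subgroup determines the class of $M$, by the non-abelian Shapiro lemma \cite[Theorem 2]{AS}. Conjugating $M$ by an element of $S$ conjugates $\psi$ by that element. The kernel of $\psi$ is the centralizer of a chief factor of $K$, so there are at most $\log|K|$ possible kernels. Each belongs to $|\mathrm{Aut}(X)|\leq|\mathrm{Aut}(S)|$ epimorphisms, on which $S$ acts freely. So this case gives at most $|\Out(S)|\log|K|$ classes.

Since $t$ and $|\Out(S)|$ are $O(\log|G|)$, the lemma follows.
\end{proof}

\begin{proposition}
\label{nonabprop}
A finite group $G$ has $O((\log|G|)^7)$ classes of maximal subgroups $M$ for which $G/\mathrm{core}_G(M)$ has non-abelian socle.
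\end{proposition}

\begin{proof}
Fix a chief series $1=G_0<\dots<G_s=G$, so that $s\leq\log|G|$. Given $M$, let $i$ be minimal with $G_i\not\leq M$. Then $G_i/G_{i-1}$ is isomorphic to a minimal normal subgroup of $G/\mathrm{core}_G(M)$, so it is non-abelian. Apply Lemma \ref{supplements} to $G/G_{i-1}$ and sum over $i$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{sharp}}

Let $G$ be a finite group and put $\ell=\log|G|$. We sort the remaining maximal subgroups by means of the crowns of Gasch\"utz \cite{Gaschutz}.

Let $\mathcal V$ be a set of representatives for the isomorphism types of $G$-modules which occur as the abelian socle of a primitive quotient of $G$. These are chief factors, so $|\mathcal V|\leq\ell$. Fix $V\in\mathcal V$, and put $H_V=G/C_G(V)$ and $q_V=|\mathrm{End}_G(V)|$. Each primitive quotient with socle $V$ is a split extension of $V$ by $H_V$. Let $R_V$ be the intersection of the kernels of these quotients. Then $G/R_V$ is the fibre product over $H_V$ of some of them, so
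$$G/R_V\cong V^{\delta}\rtimes H_V$$
for some $\delta=\delta_V\geq1$. The kernels correspond to the maximal submodules of $V^\delta$, of which there are $\nu_V=(q_V^\delta-1)/(q_V-1)$. Hence the number of classes of maximal subgroups belonging to $V$ is
$$m_V=\nu_V\,|H^1(H_V,V)|.$$

Attach to $V$ those irreducible characters $\chi$ of $G/R_V$ which are non-trivial on $V^\delta$. Their number is $k_V=k_0(H_V,V^\delta)$. The kernel of such a $\chi$ centralizes a non-zero quotient of $V^\delta$, so it lies in $C_G(V)$. Therefore the socle of $G/\ker\chi$ is a direct sum of copies of $V$. In particular, no character is attached to two members of $\mathcal V$. If $k'$ denotes the number of irreducible characters attached to none, then
\begin{equation}
\label{total}
k(G)=k'+\sum_{V\in\mathcal V}k_V\qquad\text{and}\qquad m(G)=\sum_{V\in\mathcal V}m_V+O(\ell^7),
\end{equation}
the latter by Proposition \ref{nonabprop}.

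We divide $\mathcal V$ into four parts. Let $\mathcal S$ consist of those $V$ for which $H_V$ is solvable. For $i=1,2$ let $\mathcal E_i$ consist of those $V$ which are as in Proposition \ref{affineprop}(iii) and have $\delta_V=i$. Let $\mathcal R$ be the rest.

\begin{lemma}
\label{crown}
Let $V\in\mathcal V$ and $q=q_V$.
\begin{enumerate}
\item[(i)] If $V\in\mathcal S$, then $m_V\leq k_V$.
\item[(ii)] If $V\in\mathcal E_1$, then $m_V=k_V=q$.
\item[(iii)] If $V\in\mathcal E_2$, then $m_V=q^2+q$ and $k_V=q^2+2q-1$.
\item[(iv)] If $V\in\mathcal R$, then $m_V\leq\frac23k_V+O(\ell^8)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $H=H_V$ and $\nu=\nu_V$. View the elements of the dual of $V^\delta$ as $\F_q$-linear maps $V\to\F_q^\delta$. The image of such a map is constant on its $H$-orbit. The maps of rank $1$ contribute $\nu\,k_0(H,V)$ to the sum \eqref{clifford} for $k_V$.

If $H$ is solvable, then $H^1(H,V)=0$. Indeed, either $H=1$, or a minimal normal subgroup of $H$ has order prime to $|V|$ and fixes no non-zero vector. This gives (i).

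Let $H$ be non-solvable. Then $\dim_{\F_q}V\geq2$, so every $2$-dimensional subspace of $\F_q^\delta$ is an image. Hence
\begin{equation}
\label{ranktwo}
k_V\geq\nu\,k_0(H,V)+\frac{\nu(\nu-1)}{q(q+1)}.
\end{equation}
In case (i) of Proposition \ref{affineprop} we get $m_V\leq\frac23k_V$ at once. In case (ii) put $b=c_1\ell^2$. If $\nu-1\geq3b^3$, then \eqref{ranktwo} gives $k_V\geq\frac32b\nu\geq\frac32m_V$. Otherwise $m_V\leq b\nu=O(\ell^8)$.

In case (iii), the maps with a given $2$-dimensional image form $q-1$ regular orbits. By \eqref{sl2},
$$m_V=q\nu\qquad\text{and}\qquad k_V=q\nu+(q-1)\frac{\nu(\nu-1)}{q(q+1)}.$$
This gives (ii) and (iii). If $\delta\geq3$, then $\nu-1\geq q(q+1)$, and so $k_V\geq(2q-1)\nu\geq\frac32m_V$.
\end{proof}

Put $s_i=\sum_{V\in\mathcal E_i}q_V$ for $i=1,2$.

\begin{lemma}
\label{rest}
If $G$ is non-solvable, then $k'\geq s_1+s_2$ and $k'\geq\sum_{V\in\mathcal S}k_V$.
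\end{lemma}

\begin{proof}
A character $\chi$ is counted by $k'$ whenever $G/\ker\chi$ has a non-abelian minimal normal subgroup. For $q$ even, $\SL_2(q)$ has just one natural module over $\F_2$ up to isomorphism. So distinct members $V$ of $\mathcal E_1\cup\mathcal E_2$ have distinct centralizers in $G$. Each of the simple groups $H_V$ has $q_V$ non-trivial irreducible characters, and the first inequality follows.

Let $N$ be the last term of the derived series of $G$. The characters attached to members of $\mathcal S$ are characters of $G/N$, and $k(G/N)\leq k'$ by Lemma \ref{extend}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $G$ be non-solvable. Factoring out the Frattini subgroup preserves both $m(G)$ and non-solvability, and it does not increase $k(G)$. The proposed bound increases with $k(G)$, so we may assume that the Frattini subgroup of $G$ is trivial. The same then holds for the solvable radical of $G$. Under this condition the results of Pyber \cite{Pyber} and Keller give
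\begin{equation}
\label{polylog}
\ell=O\big((\log k(G))^7\big),
\end{equation}
as shown in the proof of \cite[Corollary 3.3]{Keller}.

Put
$$\Delta=k'+s_2+\frac13\sum_{V\in\mathcal R}k_V.$$
By \eqref{total}, Lemma \ref{crown} and the inequality $|\mathcal V|\leq\ell$, we have $k(G)-m(G)\geq\Delta-O(\ell^9)$. By Lemma \ref{rest}, $s_2\leq\Delta/2$. Using Lemmas \ref{crown} and \ref{rest} once more, we find that
$$k(G)\leq3k'+\sum_{V\in\mathcal R}k_V+2s_2+s_2^2\leq3\Delta+\frac{\Delta^2}{4}\leq\Big(\frac{\Delta}{2}+3\Big)^2.$$
Thus $\Delta\geq2\sqrt{k(G)}-6$, and the upper bound follows from \eqref{polylog}.

For the second assertion, let $q\geq4$ be a power of $2$, let $V$ be the natural module for $\SL_2(q)$, and consider the perfect group $G=(V\oplus V)\rtimes\SL_2(q)$. By Lemma \ref{crown}(iii), $k(G)=(q+1)+(q^2+2q-1)=q^2+3q$ and
$$m(G)\geq q^2+q=k(G)-2q>k(G)-2\sqrt{k(G)}.$$
This completes the proof.
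\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $G$ is solvable, then $m(G)=\sum m_V\leq\sum k_V<k(G)$ by Lemma \ref{crown}(i), since the trivial character is attached to no $V$. This is the case settled by Aschbacher and Guralnick. If $G$ is non-solvable, then Theorem \ref{sharp} gives $m(G)<k(G)$ as soon as $k(G)$ is large enough. By Landau's theorem \cite{Landau}, this excludes only finitely many groups.
\end{proof}

\end{document}
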